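# Ordering Events in Curved Spacetime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Einstein's vacuum equations are, up to a conformal factor, a forbidden subposet condition. There is a finite list of finite posets such that a spacetime is locally conformal to a vacuum solution on a dense open set if and only if its sufficiently small regions contain no events ordered like a member of the list. Such a list exists for every closed, conformally invariant differential condition that is semialgebraic over $\mathbb Q$, in every dimension at least three. We also show that the finite posets occurring in a compact region determine local conformal geometry, apart from plane wave limits.

## 1. Introduction.

Write $V=\mathbb R^{1,n}$ for Minkowski space, with metric $\eta$ given by
$$\langle x,y\rangle=x^0y^0-x^1y^1-\cdots-x^ny^n .$$
Put $Q(x)=\langle x,x\rangle$ and $e=(1,0,\dots,0)$. The Euclidean norm is $|x|$, and $B_R=\{|x|<R\}$. We assume throughout that $d=n+1\ge3$.

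A *spacetime* is a smooth, time-oriented, strongly causal Lorentzian manifold $M$ of dimension $d$. Strong causality means that every event has arbitrarily small *causally convex* neighborhoods, i.e., neighborhoods containing every causal curve whose endpoints they contain. Write $x\ll y$ if a future timelike curve runs from $x$ to $y$, and $x\le y$ if a future causal (possibly constant) curve does. The *diamonds* are
$$I(x,y)=\{z:x\ll z\ll y\},\qquad J(x,y)=\{z:x\le z\le y\}.$$
A finite poset *occurs* in $U\subseteq M$ if it is isomorphic to an induced subposet of $(U,\ll)$.

Stanley [21] studied the orders in which finitely many events of $V$ can take place, and was led to the problem of which posets occur in $V$. These are the $n$-dimensional *sphere orders* [13]. Some posets occur in no Minkowski space [5], for example the Boolean lattice of rank six [14]. We ask what changes in the presence of gravity.

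**Main problem.** Suppose we know only which finite posets occur in small regions of a spacetime. Can we tell which field equations it satisfies? Can we tell which spacetime it is?

Multiplying the metric by a positive function does not change $\ll$, so only conformally invariant answers are possible. Subject to this restriction, we will see in Theorem 6.1 that every closed differential condition given by polynomial equations and inequalities with rational coefficients is equivalent to the local absence of *finitely many* posets. This applies to the vacuum equations (Corollary 6.3). It also gives a number $k$ such that any Weyl curvature, however weak, produces at most $k$ nearby events whose order is impossible in $V$ (Corollary 6.2). The second question is answered by Theorem 7.2.

The chief difficulty is that nothing is assumed about where the events of a copy of a poset lie. They may be crowded along a light ray, or spread over very different scales. Sections 2 and 3 show that a suitable poset forces a well-placed configuration in some reference frame. Sections 4 and 5 attach to this poset an apparatus that measures the metric.

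## 2. Nearly flat regions.

For basic Lorentzian geometry see [18]. An open set is *convex* if it is a normal neighborhood of each of its points. On such a set put $\sigma(x,y)=g(\xi,\xi)$, where $\xi=\exp_x^{-1}y$. This function is smooth and symmetric, and $d_x\sigma=-2g(\xi,\cdot)$.

A chart identifying an open subset of $M$ with a ball $B_R$, $R\ge j$, is *$j$-flat* if:

1. after multiplying $g$ by a positive constant we have $\|g-\eta\|_{C^j(B_j)}<1/j$, and $e$ points to the future;
2. the ball is convex, and two of its points satisfy $x\ll y$ (respectively $x\le y$) in $M$ exactly when the geodesic joining them in the ball is future timelike (respectively causal).

Every event is the origin of $j$-flat charts with arbitrarily small domains. To obtain them, magnify normal coordinates inside a causally convex subset of a convex neighborhood.

A *flat sequence* is a sequence of spacetimes $M_j$ with charts which, for every $i$, are eventually $i$-flat. By smooth dependence of geodesics on the metric, each fixed ball is then eventually convex, and $\exp_x\xi\to x+\xi$ and $\sigma(x,y)\to Q(x-y)$ smoothly on compact sets. For large $j$ we also have
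$$J(x,y)\subseteq B_{4R}\qquad(x,y\in B_R).\tag{1}$$
Indeed, causal geodesics in $B_{5R}$ have coordinate speed at most 2, so no point with $|z|=4R$ satisfies $x\le z\le y$.

The next lemma says that flatness survives arbitrarily large boosts. The scaling in its proof is that of Penrose [19].

**2.1 Lemma.** *Let $M_j$ be a flat sequence and $m_j$ a bounded sequence of events. Let $\Lambda_j:V\to T_{m_j}M_j$ be linear maps preserving time orientation, with $g(\Lambda_jx,\Lambda_jx)=\lambda_j^2Q(x)$, $\lambda_j>0$, and with $\Lambda_je$ bounded. Then the new coordinates $z'=\Lambda_j^{-1}\exp_{m_j}^{-1}z$, restricted to suitable balls, again make $M_j$ a flat sequence. Moreover, uniformly for $z,y$ in a fixed ball of the old chart,*
$$\lambda_j^{-2}\sigma(z,y)=Q(z'-y')+o\bigl(N(z')N(y')\bigr),\tag{2}$$
*where $N(x)=1+|x|+|Q(x)|$.*

**Proof.** We may take the old coordinates to be normal coordinates at $m_j$. Use null coordinates $(u,w,v)\in\mathbb R\times\mathbb R^{n-1}\times\mathbb R$, so that $Q=uv-|w|^2$. After orthogonal changes of the space coordinates on both sides,
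$$\Lambda_j(u,w,v)=(au,\lambda w,bv),\qquad \lambda^2=ab,\quad 0<b\le a=O(1).$$
Write $z_\perp=(z_w,z_v)$, and call $\{z_\perp=0\}$ the axis.

Put $h=g-\eta$. The Gauss lemma gives $h_{\mu\nu}(z)z^\nu=0$, so $h_{u\mu}=0$ on the axis. Differentiating gives $z_u\,\partial_\rho h_{uu}+h_{u\rho}=0$ there, so $h_{uu}$ vanishes to second order on the axis. By Taylor's formula, $h_{uu}$ is a quadratic form and $h_{uw}$ a linear form in $z_\perp$, with coefficient functions tending smoothly to 0.

In the new chart, with the metric divided by $\lambda^2$, these components are multiplied by $a^2/\lambda^2$ and $a/\lambda$ respectively. All other components are multiplied by factors at most 1. Since
$$z_\perp=\lambda\,\bigl(z'_w,(b/\lambda)z'_v\bigr),\qquad b/\lambda\le1,\tag{3}$$
the new metrics converge smoothly to $\eta$ on compact sets. Condition 2 is inherited on balls of slowly growing radius, because geodesics in the old ball are unique.

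Now put $E(z,y)=\sigma(z,y)-Q(z-y)$, which tends smoothly to 0. The formula for $d\sigma$ shows that $E$ vanishes to second order where $z=0$, where $y=0$, and where $z_\perp=y_\perp=0$. The first two facts give
$$E(z,y)=\int_0^1\!\!\int_0^1(1-s)(1-t)\,\partial_s^2\partial_t^2E(sz,ty)\,ds\,dt .$$
Let $\theta=|z_\perp|/|z|+|y_\perp|/|y|$ and expand the integrand. A fourth derivative of $E$ with $r$ indices transverse to the axis has coefficient $O(|z|^2|y|^2\theta^r)$. By the third fact, the derivative itself is $o(\theta^{\max(2-r,0)})$. Hence
$$E(z,y)=o\bigl(|z_\perp|^2|y|^2+|z|^2|y_\perp|^2\bigr).$$
Since $z$ is bounded and $|z_w|^2=z_uz_v-abQ(z')$, we have $|z_\perp|^2=O(bN(z'))$ and $|z|^2=O(aN(z'))$. The same holds for $y$, and (2) follows. $\Box$

**2.2 Lemma.** *In a flat sequence, fix $R$ and let $j$ be large. Assign to each cell $F$ of a finite cubical complex a nonempty open diamond $D_F$ with tips in $B_R$, so that $F\subseteq F'$ implies $D_F\subseteq D_{F'}$. Then some continuous map of the complex sends each $F$ into $D_F$.*

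**Proof.** By induction on skeleta, it suffices to show that a map of a sphere into $I(p,q)$ is null-homotopic there. Slide its image toward $p$ along the geodesics from $p$. The image stays in $I(p,q)$. It eventually enters the exponential of the intersection of the open future cone with a small ball, which is a contractible subset of $I(p,q)$. $\Box$

## 3. Rigid sets of events.

Fix a countable dense set $S\subset V$, no two of whose points are lightlike separated. Write it as an increasing union of finite sets $S_j$, regarded as posets under $\ll$. For use in Section 7, assume $\pm e,\pm2e\in S_1$.

The main result of this section is an approximate form, for finite sets in a curved spacetime, of the Alexandrov–Zeeman theorem that order automorphisms of $V$ are similarities [22].

**3.1 Theorem.** *Let $M_j$ be a flat sequence and let $f_j:S_j\to B_1\subset M_j$ be order embeddings. After passing to a subsequence, there are new coordinates as in Lemma 2.1 in which $f_j(s)\to s$ for every $s\in S$.*

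We need an elementary fact of a kind familiar in ordinal embedding [9].

**3.2 Lemma.** *Let $\omega_1,\omega_2$ map a set $L$ onto the unit sphere of $\mathbb R^n$, $n\ge2$, and let $\theta_i(k,\ell)$ be the angle between $\omega_i(k)$ and $\omega_i(\ell)$. Suppose that the two numbers $\theta_i(\ell,k)-\theta_i(\ell,k')$, $i=1,2$, never have strictly opposite signs. Then $\omega_2=R\omega_1$ for some $R\in O(n)$.*

**Proof.** Suppose that a fiber $F$ of $\omega_1$ contains two elements at $\theta_2$-distance $2r>0$. Each element of $F$ is at $\theta_2$-distance at least $r$ from one of them, and hence from every element outside $F$. Thus $\omega_2(F)$ and $\omega_2(L\setminus F)$ disconnect the sphere, which is impossible. By symmetry, $\omega_2=R\omega_1$ for a bijection $R$ of the sphere.

Given $\omega$, choose $\omega'\ne\omega$ with $R\omega'$ close to $R\omega$. Every point nearer to $\omega$ than $\omega'$ is mapped at least as close to $R\omega$. So $R$ is continuous, and likewise $R^{-1}$. Both therefore preserve weak inequalities between distances from a common point. It follows that $R$ preserves antipodes, right angles, and midpoints of nonantipodal pairs. Repeated bisection and continuity show that it preserves all angles. $\Box$

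**Proof of Theorem 3.1.** Take limits along a fixed nonprincipal ultrafilter. Relations between sequences are understood to hold for almost all $j$.

Say that a sequence $z=(z_j)$ *lies over* $x\in V$ if $f_j(s)\ll z_j\ll f_j(s')$ whenever $s\ll x\ll s'$ with $s,s'\in S$. Such a sequence lies in $B_4$, and $(f_j(s))$ lies over $s$. If $z,\tilde z$ lie over $x,\tilde x$, then density of $S$ gives
$$x\ll\tilde x\ \Rightarrow\ z\ll\tilde z,\qquad x\not\le\tilde x\ \Rightarrow\ z\not\le\tilde z.\tag{4}$$
In particular, $z$ lies over at most one point, which we denote by $\pi(z)$.

*Step 1: filling in.* Subdivide $[-i,i]^d$ into cubes of side $1/i$. For each cell $F$ choose $s_F^-\ll s_F^+$ in $S$ within $O(1/i)$ of $F$, with $s_{F'}^-\ll s_F^-$ and $s_F^+\ll s_{F'}^+$ when $F\subsetneq F'$. Apply Lemma 2.2 to the diamonds $I(f_js_F^-,f_js_F^+)$, letting $i$ grow slowly with $j$. We obtain continuous maps $\bar f_j$, on cubes exhausting $V$, such that $(\bar f_j(x_j))$ lies over $x$ whenever $x_j\to x$.

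We claim that for $s\ll s'$ in $S$, every sequence $z_j\in\Delta_j=J(f_js,f_js')$ lies over some point. Choose a closed ball $K$, with center $c\in I(s,s')$ and radius $r$, whose interior contains $J(s,s')$. By (4) and compactness, $\bar f_j(\partial K)$ misses $\Delta_j$, and $\bar f_j$ separates any two points of $K$ at distance at least $r$. Hence the homotopy
$$x\mapsto \bar f_j(c+x)-\bar f_j(c-tx),\qquad |x|=r,\quad 0\le t\le1,$$
avoids 0. It ends at an odd map, which has odd degree by Borsuk's theorem. So $\bar f_j|_{\partial K}$ has nonzero winding number about $\bar f_j(c)$, and hence about every point of the connected set $\Delta_j$. Thus $\Delta_j\subseteq\bar f_j(K)$, proving the claim.

*Step 2: choosing a frame.* Let $p,m,q$ be the sequences obtained by applying $\bar f_j$ to $-2e,0,2e$. For a timelike vector $\xi$ put $\xi^*=\xi/g(\xi,\xi)$. This inversion reverses $\ll$ on the future cone. Let $\xi_j=\exp_{m_j}^{-1}p_j$ and $\zeta_j=\exp_{m_j}^{-1}q_j$, and choose a conformal frame $\Lambda_j$ with
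$$\Lambda_je=(\zeta_j^*-\xi_j^*)^*.$$
Then $0\ll\Lambda_je\ll\zeta_j$, so Lemma 2.1 applies. In the new coordinates, with inversion taken with respect to $Q$, we have $(q_j')^*-(p_j')^*=e$. Hence $(q'_j)^*\in I(0,e)$, and this sequence has a limit $c$.

Give $\mathbb R\oplus V\oplus\mathbb R$ the bilinear form
$$[(a,x,b),(a',y,b')]=ab'+a'b-2\langle x,y\rangle .$$
The vectors $\hat x=(1,x,Q(x))$ satisfy $[\hat x,\hat y]=Q(x-y)$, and
$$T_c(a,x,b)=\bigl(a-2\langle x,c\rangle+bQ(c),\ x-bc,\ b\bigr)$$
is an isometry. To each sequence $z$ with $p\le z\le q$ we attach two nonzero null vectors, defined up to positive multiples:
$$\alpha(z)=T_{e/2}\,\widehat{\pi(z)},\qquad \beta(z)=T_c\lim\frac{\widehat{z'_j}}{N(z'_j)} .$$
The first records the position of $z$ in the poset, and the second its position in the chart. For both $\gamma=\alpha$ and $\gamma=\beta$,
$$\gamma(p)=(1,-e,1),\qquad\gamma(m)=(1,0,0),\qquad\gamma(q)=(0,0,1).$$
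Moreover, by (4) and (2),
$$\sigma(z,y)\ge0\Rightarrow[\gamma z,\gamma y]\ge0,\qquad \sigma(z,y)\le0\Rightarrow[\gamma z,\gamma y]\le0.\tag{5}$$

*Step 3: light rays through $m$.* Let $\ell$ be a sequence of null geodesics through $m$. Let $\ell^-$ be its first point that is $\ge p$, and $\ell^+$ its last point that is $\le q$. By (5), $\gamma(\ell^+)$ is orthogonal to $\gamma(m)$ and $\gamma(q)$, and pairs nonnegatively with $\gamma(p)$. Similarly $\gamma(\ell^-)$ is orthogonal to $\gamma(m)$, $\gamma(p)$ and $\gamma(\ell^+)$, and pairs nonnegatively with $\gamma(q)$. Solving these conditions gives
$$\gamma(\ell^+)=(0,\nu,0),\qquad\gamma(\ell^-)=(1,-\nu/2,0),\tag{6}$$
where $\nu=(1,\omega_\gamma(\ell))$ and $\omega_\gamma(\ell)$ is a unit vector.

Both maps $\omega_\gamma$ are onto the sphere. For $\beta$, the line spanned by $(1,\omega)$ in the new normal coordinates has $\omega_\beta(\ell)=\omega$. For $\alpha$, put $x=(1,\omega)/2$. By (4) and the intermediate value theorem, $\sigma(m_j,\bar f_j(x+t_je))=0$ for some $|t_j|\le1/4$, and (4) forces $t_j\to0$. The null geodesics through $m_j$ and these points have $\omega_\alpha(\ell)=\omega$, by (5).

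*Step 4: the order in which events are seen.* Let $p\le z\le m$. Consider the null geodesic through $\ell^+$ and $q$, and let $y=y(\ell,z)$ be its first point that is $\ge z$. Then $p\le y\le\ell^+$, and $\sigma(y,\cdot)$ vanishes at $z$, $\ell^+$ and $q$. Also $\sigma(y,m)\le0$, since otherwise $y\ll q$ or $m\ll\ell^+$. By (5),
$$\gamma(y)=(0,\nu,b),\qquad-2\le b\le0.$$
Write $\gamma(z)=(a,x,b')$, where $a=[\gamma z,\gamma q]\ge0$. Orthogonality to $\gamma(y)$ gives $2\langle\nu,x\rangle=ab$. Varying $\ell$, we find that
$$-a\le\langle(1,\omega),x\rangle\le0\quad\text{for all unit vectors }\omega.$$
Thus either $\gamma(z)=\hat x$ with $x\in J(-e,0)$, or $\gamma(z)=(0,0,\pm1)$.

The second case is impossible for $\alpha$, since $\pi(z)\ll2e$. It is also impossible for $\beta$. The two cases form disjoint compact sets of rays, and $\beta(m)$ belongs to the first. Paths from $z_j$ to $m_j$ in $J(p_j,m_j)$ would therefore supply a sequence whose value belongs to neither. So we may write $\gamma(z)=\widehat{x_\gamma(z)}$ with $x_\gamma(z)\in J(-e,0)$.

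Let $\tilde z$ be a second such sequence. The points $y(\ell,z)$ and $y(\ell,\tilde z)$ lie on one null geodesic, say with $y(\ell,z)\le y(\ell,\tilde z)$. Then $z\le y(\ell,\tilde z)$, and (5) gives $\langle\nu,x_\gamma(z)\rangle\le\langle\nu,x_\gamma(\tilde z)\rangle$ for both choices of $\gamma$. Hence the two numbers
$$\bigl\langle(1,\omega_\gamma(\ell)),\ x_\gamma(z)-x_\gamma(\tilde z)\bigr\rangle,\qquad\gamma=\alpha,\beta,\tag{7}$$
never have strictly opposite signs.

If $k$ is another sequence of null geodesics through $m$, then (6) gives
$$\langle(1,\omega_\gamma(\ell)),x_\gamma(k^-)\rangle=-\tfrac12\bigl(1-\omega_\gamma(\ell)\cdot\omega_\gamma(k)\bigr).$$
So Lemma 3.2 applies, and $\omega_\beta=R\omega_\alpha$ with $R\in O(n)$. The displayed values now agree for $\alpha$ and $\beta$, and they fill $[-1,0]$ as $k$ varies. Taking $\tilde z=k^-$ in (7) shows that $\langle(1,\omega_\gamma(\ell)),x_\gamma(z)\rangle$ is independent of $\gamma$. This holds for all $\ell$, so $x_\beta(z)=Rx_\alpha(z)$, with $R$ acting on the space coordinates.

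*Step 5: conclusion.* Put $A=T_c^{-1}RT_{e/2}$. If $z$ lies over $x\in I(-2e,0)$, then the ray of $\widehat{z'_j}$ converges to that of $A\hat x$. The first coordinate $a(x)$ of $A\hat x$ is therefore nonnegative on this diamond. It is the pairing of $\hat x$ with a nonzero null vector, so it is a nonzero affine function or a nonzero multiple of some $Q(x-y)$. Such a function changes sign near each of its zeros. Hence $a>0$ on the diamond, and $z_j'\to\varphi(x)$, where $\varphi$ is the conformal transformation induced by $A$.

By translating and dilating the source, the same argument applies to $I(-Le,Le)$ for every $L$. Compose the resulting charts with a fixed similarity so that $\varphi(0)=0$ and $d\varphi(0)$ is the identity. This similarity preserves time orientation, since $\varphi$ is weakly order-preserving. A conformal transformation normalized in this way has the form
$$\varphi_L(x)=\frac{x-Q(x)c_L}{1-2\langle x,c_L\rangle+Q(x)Q(c_L)} .$$
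The denominator is positive at all null vectors of $I(-Le,Le)$. Hence $c_L=O(1/L)$, and $\varphi_L$ tends to the identity.

Choose increasing indices $j(L)$ for which the chart is $L$-flat and $f_{j(L)}$ is within $1/L$ of $\varphi_L$ on $S_L\cap I(-Le,Le)$. Finally, pass to normal coordinates at the new origins. These have the form of Lemma 2.1, because the points with new coordinates $0$ and $e$ lie in the old ball $B_4$ by (1). $\Box$

## 4. From light signals to posets.

A poset cannot assert that two events are exactly lightlike separated. It can, however, force such events to exist.

A *construction* is a finite list of variables $x$, each with a *home* $\bar x\in V$, together with finitely many *tests* of the form $x\ll y$ or $x\not\le y$. Homes need not be distinct. Each variable is either *free* or *bound* to $d$ earlier variables $a_1,\dots,a_d$. In the bound case we require the vectors $\bar x-\bar a_k$ to be null and linearly independent.

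A flat sequence *solves* the construction if, for all large $j$, the variables can be given values in $M_j$ that converge to their homes, pass the tests, and satisfy $\sigma(a_k,x)=0$ for each bound variable $x$ and each $k$. By the implicit function theorem, a bound variable is then a uniquely determined smooth function of $a_1,\dots,a_d$ near their homes. These functions converge smoothly to their counterparts in $V$.

**4.1 Theorem.** *For every construction there are finite sets $\mathcal L_1,\mathcal L_2,\dots$ of finite posets with the following properties.*

*(a) If a flat sequence solves the construction, then for each $i$ there is $R$ such that some member of $\mathcal L_i$ occurs in $B_R\subset M_j$ for all large $j$.*

*(b) If $M_j$ is a flat sequence and some member of $\mathcal L_j$ occurs in $B_1\subset M_j$ for every $j$, then a subsequence, with new charts, solves the construction.*

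**Proof.** Subdivide $[-1,1]^d$ into cubes of side $1/L$, where $L$ will be chosen below. Take the elements of $S_i$, two symbols $x^\pm$ for each variable, and two symbols $x_F^\pm$ for each bound variable and each cell $F$. Let $\mathcal L_i$ consist of all partial orders on this set that induce the given order on $S_i$ and satisfy the following conditions.

1. $x^-<x^+$. For $s\in S_i$, we have $s<x^-$ if $s\ll\bar x$, and $x^+<s$ if $\bar x\ll s$.
2. $x^-<x_F^-<x_F^+<x^+$. If $F\subsetneq F'$, then $x_{F'}^-<x_F^-$ and $x_F^+<x_{F'}^+$.
3. If $F$ lies in the facet $u_k=1$, then $a_k^+<x_F^-$ or $x_F^+<a_k^-$, according as $\bar a_k$ is earlier or later than $\bar x$. If $F$ lies in the facet $u_k=-1$, then $a_k^-\not<x_F^+$ and $x_F^-\not<a_k^+$.
4. $x^+<y^-$ for each test $x\ll y$, and $x^-\not<y^+$ for each test $x\not\le y$.

For (b), use the charts of Theorem 3.1. By condition 1 and (1), the diamonds $I(x^-,x^+)$ shrink to $\bar x$. We choose values $x\in I(x^-,x^+)$ in order, arbitrarily for free variables. For a bound variable, condition 2 and Lemma 2.2 give a continuous map $h:[-1,1]^d\to I(x^-,x^+)$ with $h(F)\subseteq I(x_F^-,x_F^+)$. By condition 3, $\sigma(a_k,h(u))$ is positive when $u_k=1$ and negative when $u_k=-1$. By the Poincaré–Miranda theorem, $d$ continuous functions with these signs have a common zero $u$. Put $x=h(u)$. The tests hold by condition 4.

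For (a), fix a solution with $j$ large, and put each $s\in S_i$ at its own coordinates. This induces the correct order, since $S_i$ has no lightlike pairs. For a bound variable $x$, the map $\Phi=(\sigma(a_k,\cdot))_{k=1}^d$ is a diffeomorphism near $x$. Both it and its inverse have Lipschitz constants at most some $\kappa$ depending only on the construction. Let $u_F$ be the center of $F$, and for small $\rho>0$ put
$$x_F^\pm=\Phi^{-1}(\rho u_F)\pm4\kappa\sqrt d\,(1+\dim F)\frac{\rho}{L}\,e,\qquad x^\pm=x\pm K\rho e .$$
Use the second formula for free variables too. For $K$ large, condition 2 holds. If $F$ lies in a facet $u_k=\epsilon$, then
$$\sigma(a_k,x_F^\pm)=\epsilon\rho+O(\rho/L),$$
with a constant depending only on the construction. Fix $L$ so large that this has the sign of $\epsilon$. Condition 3 then holds as soon as $a_k^\pm$ are sufficiently close to $a_k$.

We therefore choose $\rho$ for the last variable first, and then successively smaller values for the earlier ones. Conditions 1 and 4 hold when all these values are small, since $\ll$ and $\not\le$ are open relations in the chart. Every required relation and nonrelation survives a small perturbation, so we may take all the points to be distinct. $\Box$

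NOTE. Replacing exact incidences by strict inequalities at rapidly decreasing scales is an idea from Mnëv's universality theorem [16]. The topological argument above takes the place of convexity in that setting.

## 5. Computing with light signals.

We next do arithmetic in the manner of von Staudt, using the local additions defined by a web of curves [2]. In curved spacetime these operations satisfy the ring axioms only approximately, but this is enough to decide strict inequalities exactly.

**5.1 Lemma.** *There is a construction with only free variables and no tests, including a variable $o$ with home $0$, with the following properties. Any solution along a flat sequence determines coordinates $X_j$ on a fixed neighborhood of $0$, with $X_j(o)=0$. They converge smoothly to coordinates $X_\infty$ that depend only on the construction. Given further free variables with home $0$, and an integer polynomial $P$ in their $X_j$-coordinates, one can add variables and tests so that a solution extends to them if and only if $P>0$ for all large $j$.*

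**Proof.** Choose past null vectors $l_0,\dots,l_{2d+1}$, any $d$ of them linearly independent. Choose spacelike vectors $w_i$ with $\langle l_i,w_i\rangle\ne0$. Besides $o$, introduce for each $i$ free variables with homes $l_i+\nu$, where $\nu$ runs through a basis of $w_i^\perp$ consisting of null vectors. Their $d-1$ light cones meet near $l_i$ in a curve. In the flat limit this curve passes through $l_i$ with tangent $w_i$.

For $x$ near 0, let $u_i(x)$ be the point of this curve that is lightlike separated from $x$. It is a bound variable with home $l_i$. Call the fibers of $u_i$ the *$i$-leaves*. They are pieces of light cones, and in the flat limit the leaf through 0 has tangent space $l_i^\perp$. The intersection of $d$ leaves with distinct indices, passing through given variables, is again a bound variable.

Let $\Sigma$ be the surface cut out by the leaves through $o$ with indices $4,\dots,d+1$. The leaves with indices $0,1,2,3$ cut out four pairwise transverse families of curves on $\Sigma$. Let $\Gamma$ be the 0-curve through $o$. For $x,y\in\Gamma$ and $i\in\{2,3\}$, define $x\oplus_iy$ by three moves. Starting at $y$, follow an $i$-curve to the 1-curve through $o$, then a 0-curve to the 1-curve through $x$, and then an $i$-curve back to $\Gamma$. We have
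$$x\oplus_io=o\oplus_ix=x$$
exactly, whatever the metric. Reversing the moves constructs the solution $y=z\ominus x$ of $x\oplus_2y=z$. Put
$$\mu(x,y)=\bigl((x\oplus_3y)\ominus x\bigr)\ominus y .$$
Then $\mu(x,o)=\mu(o,y)=o$, so $t(x)=\partial_y\mu(x,y)|_{y=o}$ is a well-defined real number, with $t(o)=0$.

We claim that $t$ is a coordinate on $\Gamma$ for a suitable choice of $w_3$. Parametrize the curves so that $(\xi,\zeta)=(u_1,u_0)$ are coordinates on $\Sigma$, and put $r_i=\partial_\zeta u_i/\partial_\xi u_i$. Following the three moves to first order in $y$ gives
$$t(x)=\frac{r_3(x)\,r_2(o)}{r_3(o)\,r_2(x)}-1 .$$
In the flat limit, regarding $u_3(x)$ as a point of $V$, we have
$$r_3(x)=\frac{\langle u_3(x)-x,\partial_\zeta\rangle}{\langle u_3(x)-x,\partial_\xi\rangle},\qquad
\partial_\xi u_3(0)=\frac{\langle l_3,\partial_\xi\rangle}{\langle l_3,w_3\rangle}\,w_3 .$$
Consequently
$$\partial_\xi t(0)=C_0+\frac{\langle w_3,v\rangle}{\langle w_3,l_3\rangle},\qquad v=\frac{\langle l_3,\partial_\xi\rangle}{\langle l_3,\partial_\zeta\rangle}\,\partial_\zeta-\partial_\xi,$$
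where $C_0$ and $v\neq 0$ do not depend on $w_3$. The vector $v$ is tangent to $\Sigma$, so it is orthogonal to $l_4$, whereas $l_3$ is not. Thus $v$ is not parallel to $l_3$, and we can choose $w_3$ with $\partial_\xi t(0)\ne0$. The claim follows for large $j$.

Identify points of $\Gamma$ with their $t$-values. The exact identities above give
$$\begin{aligned}x\oplus_2y&=x+y+O(x^2+y^2),\\ x\ominus y&=x-y+O(x^2+y^2),\\ \mu(x,y)&=xy\,(1+O(|y|)).\end{aligned}\tag{8}$$
By smooth convergence, the same constants serve in every flat sequence once $j$ is large. Define the coordinates $X_j(p)$ to be the $d$ points where $\Gamma$ meets the leaves through $p$ with indices $d+2,\dots,2d+1$.

Given $P$, introduce a variable $\tau\in\Gamma$ as a coordinate of a new free variable. Starting from $\tau$, use (8) to multiply by coordinates, add and subtract. This constructs $y\in\Gamma$ with
$$|y-P\tau|\le C\tau^2,$$
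where the integer $C$ depends only on $P$ and the construction. Adding $C+1$ copies of $\mu(\tau,\tau)$ constructs $y'=(C+1+O(|\tau|))\tau^2$.

Now require $\tau>0$ and $y>y'$. These are permissible tests, since $y>y'$ is equivalent to $u_1(y')\ll y$ or to $u_1(y)\ll y'$, according to the orientation of $t$ in the flat limit. For large $j$ the tests imply $P>0$. Conversely, if $P>0$, they hold for all sufficiently small $\tau>0$. $\Box$

Regard the $k$-jet of a metric at $0\in\mathbb R^d$ as its Taylor polynomial of degree $k\ge1$. A *conformal law* is a set $Z$ of $k$-jets of Lorentzian metrics that is

- closed in the set of all Lorentzian $k$-jets,
- semialgebraic over $\mathbb Q$, and
- invariant under changes of coordinates and under multiplication by positive smooth functions.

A spacetime *obeys* $Z$ at an event if its jet there belongs to $Z$. Examples are the vanishing of the Weyl tensor for $d\ge4$, of the Cotton tensor for $d=3$, and of the Bach tensor for $d=4$.

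**5.2 Theorem.** *For every conformal law $Z$ there are finitely many constructions with the following properties. If a flat sequence solves one of them, then $Z$ fails somewhere in $M_j$ for all large $j$. If $Z$ fails at the origin of every term of a flat sequence, then a subsequence solves one of them.*

**Proof.** Start with Lemma 5.1. Fix a rational vector $v_0$ that is future timelike at the origin in the coordinates $X_\infty$. Let $G_j$ be the metric in the coordinates $X_j$, multiplied by a function so that $G_j(v_0,v_0)\equiv1$. Then $G_j\to G_\infty$ smoothly near 0. Let $H_j$ be the $k$-jet of $G_j$ at 0.

A quadratic form vanishing on the null cone of $G_\infty(0)$ is a multiple of $G_\infty(0)$. So there are future null vectors $v_1,\dots,v_r$ such that the evaluations at $v_0,\dots,v_r$ form a basis of the linear functionals on quadratic forms. For $i\ge1$, choose small rational open boxes $W_i\ni v_i$ on whose closures this remains true.

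For $a\in\{0,\dots,k\}^d$ and $1\le i\le r$, introduce free variables $p_a,q_{ai}^\pm$ with home 0, and tests
$$p_a\ll q_{ai}^+,\qquad p_a\not\le q_{ai}^-.\tag{9}$$
We identify these variables with their $X_j$-coordinates. Let $\Omega$ be the set of their values for which there exist $\delta\in(0,1/2)$, vectors $v_{ai}\in W_i$, and a $k$-jet $H$ such that
$$H(v_0,v_0)\equiv1,\qquad H(\delta a)(v_{ai},v_{ai})=0,\qquad\operatorname{dist}(H,Z)>\delta^{1/3},$$
$$|p_a-\delta a|<\delta^{2k+3/2},\qquad|q_{ai}^\pm-\delta a-\delta^{k+1}v_{ai}|<\delta^{2k+3/2}.$$
The set $\Omega$ is open, and it is semialgebraic over $\mathbb Q$ by quantifier elimination. By the finiteness theorem [20, §2.4], such a set is a finite union of sets, each defined by finitely many strict inequalities with integer coefficients. Lemma 5.1 turns each of these into a construction, to which we add the tests (9).

Suppose that a flat sequence solves one of the constructions. Since $p_a\to0$, we have $\delta\to0$. By (9), the segment from $q_{ai}^-$ to $q_{ai}^+$ contains a point $q$ with $\sigma(p_a,q)=0$. Using
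$$\sigma(p,q)=g_p(q-p,q-p)+O(|q-p|^3),\tag{10}$$
we get $G_j(\delta a)(v_{ai},v_{ai})=O(\delta^{k+1/2})$. The choice of the boxes gives $G_j(\delta a)-H(\delta a)=O(\delta^{k+1/2})$, and by Taylor's theorem the same bound holds for $(H_j-H)(\delta a)$.

A polynomial of degree at most $k$ is determined by its values on $\{0,\dots,k\}^d$. Hence the coefficients of degree $s$ of $H_j-H$ are $O(\delta^{k+1/2-s})$. So $H_j-H=O(\delta^{1/2})$, and $H_j\notin Z$ for large $j$.

Conversely, suppose that $Z$ fails at each origin. Put the variables of Lemma 5.1 at their homes, so that $H_j\notin Z$. For each large $j$ take $H=H_j$ and $\delta$ sufficiently small. Choose $v_{ai}\in W_i$ null for $H(\delta a)$, and put
$$p_a=\delta a,\qquad q_{ai}^\pm=\delta a+\delta^{k+1}\bigl(v_{ai}\pm\delta^{k+3/4}v_0\bigr).$$
These values lie in $\Omega$, because $Z$ is closed. By (10), $\sigma(p_a,q_{ai}^\pm)$ is a positive multiple of
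$$\pm2\delta^{k+3/4}G_j(\delta a)(v_{ai},v_0)+O(\delta^{k+1}),$$
so (9) holds. One of the finitely many pieces of $\Omega$ is used for infinitely many $j$. $\Box$

## 6. Which laws can be read from the orders?

We can now prove our main theorem.

**6.1 Theorem.** *For every conformal law $Z$ in dimension $d\ge3$ there is a finite set $\mathcal L$ of finite posets such that, for every spacetime $M$ and event $o\in M$, the following are equivalent.*

*(i) $M$ obeys $Z$ on a neighborhood of $o$.*

*(ii) There is a neighborhood of $o$ in which no member of $\mathcal L$ occurs.*

**Proof.** Apply Theorem 4.1 to each construction of Theorem 5.2, and let $\mathcal L_i$ be the union of the resulting $i$th lists.

Suppose that $Z$ fails at an event. Magnifying normal coordinates there gives a flat sequence. By Theorems 5.2 and 4.1(a), every neighborhood of the event contains a member of $\mathcal L_i$. Thus (ii) implies (i) for every choice $\mathcal L=\mathcal L_i$.

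Suppose that the converse fails for every choice. Then for each $j$ there are a spacetime $M_j$ and an event $o_j$ such that $Z$ holds near $o_j$, while members of $\mathcal L_j$ occur in all neighborhoods of $o_j$. Replace $M_j$ by a causally convex neighborhood of $o_j$ on which $Z$ holds, and choose a $j$-flat chart at $o_j$. By Theorem 4.1(b), a subsequence with new charts solves one of the constructions. By Theorem 5.2, $Z$ fails somewhere in some $M_j$, a contradiction. $\Box$

**6.2 Corollary.** *For each $n\ge2$ there is a number $k$ with the following property. A spacetime of dimension $n+1$ is locally conformally flat if and only if each event has a neighborhood in which every set of at most $k$ events forms an $n$-dimensional sphere order.*

**Proof.** Necessity is clear. By the Weyl–Schouten theorem, local conformal flatness is the vanishing of the Weyl tensor, or of the Cotton tensor if $d=3$. Let $\mathcal L$ be the list for this law. No member of $\mathcal L$ occurs in $V$, since by dilation it would occur in every neighborhood of 0. Take $k$ to be the largest size of a member of $\mathcal L$. $\Box$

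**6.3 Corollary.** *For each $d\ge3$ there is a finite set $\mathcal L$ of finite posets such that the following are equivalent for every spacetime $M$ of dimension $d$.*

*(i) Every event has a neighborhood in which no member of $\mathcal L$ occurs.*

*(ii) Near each point of a dense open subset of $M$, the metric is conformal to a solution of $\operatorname{Ric}=0$.*

**Proof.** We use the following facts from [1, 6]. A conformal structure has a canonical vector bundle of rank $d+2$, the tractor bundle, with an indefinite metric and a compatible connection $\nabla$. In coordinates, their coefficients are rational functions over $\mathbb Q$ of the 2-jet of $g$. A nonzero parallel section has a component $\phi$ which is nonzero on a dense open set, where $\phi^{-2}g$ is Einstein. This metric is Ricci-flat exactly when the section is null, and every Einstein metric in the conformal class arises in this way.

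Let $\Theta$ be the curvature of $\nabla$. Let $K_i$ be the subspace of each fiber annihilated by $\Theta,\nabla\Theta,\dots,\nabla^i\Theta$. Rescaling $g$ changes $\nabla^i\Theta$ only by terms linear in lower derivatives of $\Theta$, so $K_i$ is conformally invariant. The condition that $K_{d+2}$ contain a nonzero null vector is therefore a conformal law $Z$ on $(d+5)$-jets. By Theorem 6.1, it suffices to show that (ii) holds if and only if $M$ obeys $Z$ everywhere.

A parallel section lies in every $K_i$. So (ii) implies $Z$ on a dense set, and hence everywhere.

Conversely, assume $Z$. On a dense open set the dimensions of $K_0\supseteq\cdots\supseteq K_{d+2}\ne0$ are locally constant, and locally $K_i=K_{i+1}$ for some $i\le d+1$. Differentiating the equations that define $K_i$ shows that $\nabla$ preserves $K_i$. The connection is flat on $K_i$, because $\Theta$ vanishes on it. Hence a null vector of $K_{d+2}$ extends to a local parallel null section, and (ii) follows. $\Box$

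The curvature conditions in this proof are of the kind studied by Gover and Nurowski [7]. Omitting the word "null" gives the same corollary for the vacuum equations with an unspecified cosmological constant.

The earlier result closest to Corollary 6.2 is due to Nenashev and Baranovskii [17]. They characterize conformal flatness in dimension four by a closure property of eight events with sixteen exactly lightlike separations. The copies in Theorem 6.1 need no such coincidences, since they persist when the events are moved slightly. In particular, if $Z$ fails somewhere in an open region, then a Poisson sample of the region contains a member of $\mathcal L$ with probability tending to 1 as its density grows.

Expressing gravity through finite posets is the aim of the causal set program [3]. Reconstruction results there, such as those of Braun [4] and Madsen [10, 11], use the number of events as a measure of volume. Theorem 6.1 uses only the absence of finitely many posets.

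NOTE. The restriction to small neighborhoods cannot be dropped. Draw the Hasse diagram of any finite poset in $V$ with timelike edges that do not cross. A thin neighborhood of the drawing is a flat spacetime in which that poset occurs.

Because of the compactness argument, we obtain no bound on the size of the posets in $\mathcal L$.

**Problem.** Find explicit lists for Corollaries 6.2 and 6.3 when $d=4$.

## 7. Do the orders determine the spacetime?

The theorem of Hawking, King, McCarthy and Malament [8, 12] states that a bijection between spacetimes which preserves $\ll$ in both directions is a smooth conformal map. (See [15] for all dimensions $d\ge3$.) We now obtain a version in which no map is given, only the isomorphism types of finite subposets.

Write $T(x,y)=y^0-x^0$ for elapsed coordinate time.

**7.1 Lemma.** *For all sufficiently large $j$, every order embedding $f$ of $S_j$ into the unit ball of a $j$-flat chart satisfies*
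$$T(f(-e),f(e))\le\tfrac34\,T(f(-2e),f(2e)),$$
$$\sigma(f(-e),f(e))\ge\tfrac15\,\sigma(f(-2e),f(2e)).$$

**Proof.** Otherwise apply Theorem 3.1 to a sequence of counterexamples. The ratio of the two values of $\sigma$ tends to $1/4$. Next, $\|\Lambda_j\|=O((\Lambda_je)^0)$, and the differential of $\exp_{m_j}$ tends to the identity. So the old time coordinate, measured from $m_j$ and divided by $(\Lambda_je)^0$, converges along a subsequence to a linear function of the new coordinates with value 1 at $e$. The ratio of the two values of $T$ therefore tends to $1/2$, a contradiction. $\Box$

By a *plane wave* we mean a metric
$$du\,dv+A_u(w,w)\,du^2+A'_u(w,dw)\,du-A''_u(dw,dw),\tag{11}$$
where $A_u,A'_u,A''_u$ are bilinear forms depending smoothly on $u$, and $A''_u$ is positive definite. Minkowski space is an example.

**7.2 Theorem.** *Let $M$ and $M'$ be spacetimes of dimension $d\ge3$, and let $K\subseteq M'$ be compact. Suppose that every finite poset occurring in $M$ occurs in $K$. Then each point of a dense open subset of $M$ has a neighborhood conformal to an open subset of $M'$ or of a plane wave.*

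**Proof.** Fix a large $j$ as in Lemma 7.1. Cover $K$ by causally convex open sets $U_1,\dots,U_r$, each lying in the unit ball of a very flat chart. By Lemma 2.1, we can make these charts so flat that all the charts $\exp_m\circ\Lambda$ with $m\in B_1$ and $|\Lambda e|\le20$ are $j$-flat.

Take a chain of $r+1$ events in an arbitrarily small diamond of $M$. An embedding into $K$ of a finite set containing this chain sends two of its events into the same $U_i$, along with everything between them. There are finitely many choices of the pair and of $i$. So for one pair, all finite subsets of the open diamond between them occur in one set $U=U_i$; otherwise the union of the chain with a counterexample for each choice would not occur in $K$. It suffices to find the required neighborhood inside this diamond.

Choose a chart there so flat that $s\mapsto x+2^{-k}s$ is an order embedding of $S_j$ for all $x\in B_{1/4}$ and $k\ge0$. Let $D$ be the union of the images for rational $x$. Choose embeddings $f_l$ into $U$ of finite sets exhausting $D$. For each $l$, take a chart $\exp_m\circ\Lambda$ in which $f_l(-e)=0$ and $f_l(e)=e/5$. By (1), the points of $I(-e,e)$ are sent into its unit ball.

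Pass to a subsequence along which the base points, the orthogonal changes of coordinates, and the numbers $a,b$ in the proof of Lemma 2.1 all converge. The Taylor expansions in that proof, together with (3), show that the rescaled metrics converge smoothly. If $\lim b>0$, the limit is a rescaled piece of $M'$. If $a\to0$, it is flat. If $b\to0$ and $\lim a>0$, then $\lambda$ and $b/\lambda$ tend to 0, and the limit has the form (11).

We may also assume that $f_l$ converges pointwise on $D\cap I(-e,e)$ to a map $\varphi$. For rational $x\in B_{1/4}$ put $x_k^\pm=x\pm2^{-k}e$. The reverse triangle inequality gives
$$\sigma(f_l(x-2e),f_l(x+2e))\ge\sigma(f_l(-e),f_l(e)).$$
Apply the second inequality of Lemma 7.1 repeatedly in the old chart. Apply the first repeatedly in the new chart, from the first scale at which all the sets $x+2^{-k}S_j$ lie in $I(-e,e)$. For large $k$, uniformly in $x$, we obtain
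$$\sigma(\varphi x_k^-,\varphi x_k^+)\ge5^{-k-3},\qquad T(\varphi x_k^-,\varphi x_k^+)=O\bigl((3/4)^k\bigr).$$

The second estimate makes $\varphi$ uniformly continuous on $D\cap B_{1/4}$, so it extends continuously to $B_{1/4}$. If $x\ll y$, then $\varphi x\le\varphi y$. Inserting one of the small diamonds between $x$ and $y$ and using the first estimate improves this to $\varphi x\ll\varphi y$. Conversely, if $\varphi x\ll\varphi y$, then $x'\ll y'$ for all $x',y'\in D$ sufficiently near $x,y$, and so $x\ll y$.

It follows that $\varphi$ is injective, and hence open by invariance of domain. It therefore maps a small diamond onto a diamond of the limit metric, preserving $\ll$ in both directions. By the Hawking–King–McCarthy–Malament theorem it is conformal there. $\Box$

Plane waves cannot be omitted from the statement. The metrics (11) arising in the proof are Penrose limits of $M'$ [19], and their small regions inherit only posets that already occur in a compact part of $M'$. On the other hand, all scalar polynomial curvature invariants of a plane wave vanish. So if some complete contraction of a power of the Weyl tensor of $M$ is nonzero on a dense set, as in the Schwarzschild and Kerr exteriors, then a dense open subset of $M$ is locally conformal to $M'$ itself.
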